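\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,latexsym}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Rm}{Remark}[section]
\newtheorem{Ope}{Open Problem}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
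\newcommand{\fin}{\hfill$\Box$}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1.}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Stable Knot Solitons in the Two-Component Ginzburg-Landau Model and the
Failure of $\delta$-Regularity for Coulomb-Yang-Mills-Higgs Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it We prove that the two-component Ginzburg-Landau energy on $\R^3$
has smooth local minimizers of finite energy and non zero Hopf invariant $Q$ when the
Ginzburg-Landau parameter is large or infinite. In the second case there are infinitely
many of them. Their energy is comparable to $Q^{3/4}$. Such knot solitons were conjectured
by Babaev, Faddeev and Niemi in 2002, and later studies had suggested that they do not
exist. In the second part of the paper we consider two Lagrangians proposed by Rivi\`ere
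as regularisations of the Dirichlet energy of maps into $\Sp^2$ : the
Coulomb-Yang-Mills-Higgs Lagrangian and its limit $\cR_\tau$. We show that his
$\delta$-regularity theorems for minimizers are false for smooth stable critical points,
and that sequences of smooth critical points of small energy can lose compactness
everywhere. This answers his first open problem in the negative.}

\section{Introduction}

A knot soliton is a smooth and stable static field of finite energy on $\R^3$ to which is
attached a map $u:\R^3\cup\{\infty\}\to\Sp^2$ with non zero Hopf invariant $Q(u)$. The
model case is the Faddeev-Skyrme Lagrangian \cite{FN}
\[
FS(u):=\frac18\int|du|^2+|u^\ast\om|^2\ dx^3\ ,
\]
where $\om$ is the area form of $\Sp^2$. A.Vakulenko and L.Kapitanskii \cite{VK} proved
that $FS(u)\ge c\,|Q(u)|^{3/4}$, and F.H.Lin and Y.Yang \cite{LY} obtained minimizers for
infinitely many values of $Q$. It is the quartic term which prevents these fields from
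shrinking to a point.

In 2002 E.Babaev, L.Faddeev and A.Niemi \cite{BFN} proposed that, in a superconductor with
two condensates, the ordinary magnetic energy could play the role of the quartic term. The
fields are now a map $\psi=(\psi_1,\psi_2)$ into $\C^2$ and a real one form $a$. With
$d_a\psi:=d\psi-i\,a\,\psi$, the {\it two-component Ginzburg-Landau energy} is
\be
\label{GL}
E_\kappa(\psi,a):=\int\frac12|d_a\psi|^2+\frac12|da|^2
+\frac{\kappa^2}{4}(1-|\psi|^2)^2+W(\psi)\ dx^3\ .
\ee
We allow the {\it London limit} $\kappa=+\infty$. In that case the third term is replaced
by the constraint $|\psi|\equiv1$, and the energy is $+\infty$ if the constraint is
violated. The potential $W:\C^2\to[0,+\infty)$ is any smooth function such that
\be
\label{W}
W(e^{i\theta}\xi)=W(\xi)\ ,\qquad\min_{\Sp^3}W=0\ ,\qquad
W(\xi/|\xi|)\le W(\xi)\quad\mbox{for }|\xi|\ge1\ .
\ee
Examples are $W=0$, the anisotropy $(c_1|\psi_1|^2-c_2|\psi_2|^2)^2$ and the Josephson
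coupling $c_1|\psi_1-\psi_2|^2$, with $c_1,c_2>0$.

Let $u:=\hf(\psi)$ be the image of $\psi/|\psi|$ by the Hopf fibration. For $W=0$ and
$\kappa=+\infty$, if $\eta$ denotes twice the supercurrent, the energy (\ref{GL}) is the
case $\tau=1$ of
\be
\label{Rtau}
\cR_\tau(u,\eta):=\frac18\int|du|^2+|\eta|^2+\tau\,|d\eta-u^\ast\om|^2\ dx^3\ .
\ee
Since $\cR_1(u,0)=FS(u)$, Babaev, Faddeev and Niemi conjectured that two-component
Ginzburg-Landau models possess knot solitons.

The evidence collected since then has been mostly negative. One may choose
$d\eta=u^\ast\om$ and then shrink the configuration, so the infimum of $\cR_1$ is
{\bf zero in every homotopy class} (J.M.Speight \cite{Sp}). A soliton can thus only be a
local minimizer. In the computations of \cite{Wa} and \cite{JHS} the knots collapse.
J.J\"aykk\"a and J.M.Speight \cite{JS} followed the Faddeev-Skyrme solitons with $Q=1,2,3$
while switching on the coupling with $\eta$, saw them disappear, and concluded that the
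conjecture is very probably false. On the other side, Babaev \cite{Ba} gave physical
arguments for metastability and suggested that large charges are more favourable. Stable
knots were found numerically in \cite{RGB} after adding to (\ref{GL}) a strong
current-current interaction. We know of no earlier existence theorem for knot solitons of
(\ref{GL}) itself. Our first result proves the conjecture for $\kappa$ large or infinite,
which includes the model tested in \cite{JS}.

\begin{Th}
\label{th-sol}{\bf [Existence of stable knot solitons]}
Let $W$ satisfy (\ref{W}). There exist $R_0$ and $C$, depending only on $W$, such that for
every $R\ge R_0$ and every $\kappa\in[R,+\infty]$ the energy $E_\kappa$ has a smooth
critical point $(\psi,a)$ on $\R^3$ with the following properties.
\begin{itemize}
\item[i)] We have $1/2\le|\psi|\le1$, the map $u=\hf(\psi)$ has a limit at infinity, and
\[
C^{-1}R^4\le Q(u)\le C\,R^4\ ,\qquad C^{-1}R^3\le E_\kappa(\psi,a)\le C\,R^3\ .
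\]
\item[ii)] There exists $\delta>0$, depending only on $R$ and $W$, such that
\[
E_\kappa(\psi+\varphi,a+b)\ge E_\kappa(\psi,a)
\]
for all compactly supported $(\varphi,b)\in W^{1,2}$ with
$\|\varphi\|_{L^2(\R^3)}+\|b\|_{W^{1,2}(\R^3)}<\delta$.
\end{itemize}
In particular $E_\infty$ has stable knot solitons in infinitely many Hopf classes.\fin
\end{Th}

\begin{Rm}
The constant $R_0$ comes from a compactness argument, and the theorem says nothing about
the small charges studied in \cite{JS}. Observe also that $\kappa$ is large compared to
$W$. This is the regime in which the reduction to (\ref{Rtau}) is accurate. It does not
include the sum of two decoupled quartic potentials written in \cite{BFN}.\fin
\end{Rm}

The Lagrangian (\ref{Rtau}) has appeared recently for a different reason. In order to
construct harmonic maps from $\B^3$ into $\Sp^2$ by minmax methods while penalising
topological singularities, T.Rivi\`ere \cite{Riv} introduced the
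{\it Coulomb-Yang-Mills-Higgs Lagrangian}
\[
CYMH^{\la,\mu}_\ep(u,A):=\frac12\int|A|^2+\mu\left(\frac{|d_Au|^2}{\ep}+\ep\,|F_A|^2
+\frac{\la}{2\ep^3}(1-|u|^2)^2\right)dx^3\ .
\]
Here $u$ and the one form $A$ take values in $\mathfrak{su}(2)$, $d_Au=du+[A,u]$ and
$F_A=dA+A\wedge A$. He obtained $\cR_\tau$ as the limit of this Lagrangian for
$\mu=\tau/\ep$ and $\ep\to0$. For {\bf minimizers} he proved $\delta$-regularity theorems
which are uniform in $\ep$ and in $\tau$ (\cite{Riv}, Section 4 and Theorem 6.1). They say
that if the energy in a ball of radius $r$ is less than $\delta\,r$, and if $|u|$ is close
to $1$ there, then $\nabla u$ is bounded in a smaller ball independently of $\ep$ or
$\tau$. As a consequence, minimizers converge to harmonic maps away from a one dimensional
set. Open Problem 1 of \cite{Riv} asks for the extension of this analysis, and in
particular of the two $\delta$-regularity theorems, to smooth or stationary critical points.
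We show that there is no such extension.

Below, critical points are taken with respect to compactly supported smooth variations, and
{\it stable} means that the second variation is non negative. Smooth critical points are
of course stationary.

\begin{Th}
\label{th-R}{\bf [Failure of $\delta$-regularity for $\cR_\tau$]}
There exists $c>0$ such that the following holds.
\begin{itemize}
\item[i)] For every small $\tau>0$ there is a smooth stable critical point
$(u_\tau,\eta_\tau)$ of $\cR_\tau$ on $\B_1(0)$ with
\[
\cR_\tau(u_\tau,\eta_\tau)\le c^{-1}\sqrt\tau\qquad\mbox{and}\qquad
\osc_{\B_{\sqrt\tau}(0)}u_\tau\ge c\ .
\]
\item[ii)] For every $\delta>0$ there are $\theta\in(0,\delta)$, a sequence $\tau_k\to0$
and smooth critical points $(u_k,\eta_k)$ of $\cR_{\tau_k}$ on $\B_1(0)$ whose energy
densities converge, as Radon measures, to $\theta\,dx^3$, and such that
\[
\liminf_{k\to+\infty}\ \osc_Du_k\ge c\qquad\mbox{for every ball }D\subset\B_1(0)\ .
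\]
\end{itemize}
\fin
\end{Th}

\begin{Th}
\label{th-C}{\bf [Failure of $\delta$-regularity for $CYMH$]}
Fix $\la>0$ and $\mu>0$ and put $\tau:=\mu\,\ep$. Both statements of theorem~\ref{th-R}
hold for $CYMH^{\la,\mu}_\ep(u,A)$ in place of $\cR_\tau(u,\eta)$. In both of them
$|u|\le1$, and $|u|\to1$ uniformly as $\ep\to0$.\fin
\end{Th}

\begin{Rm}
These examples contain no monopole, and by i) a bound on the Morse index does not exclude
them. What fails is the propagation of the smallness of the scaled energy from the scale
$1$ down to the scale $\sqrt\tau$. This is the step for which minimality is used in
\cite{Riv}.\fin
\end{Rm}

Let us explain the mechanism. A configuration of size $R$ can carry a charge $Q\simeq R^4$
with an energy of order $R^3$. On average, losing one unit of charge therefore saves only
an energy of order $1/R$. On the other hand $Q$ is the degree of $\psi/|\psi|$, and it can
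only change if this $\Sp^3$-valued map concentrates somewhere. By a theorem of R.Schoen and
K.Uhlenbeck \cite{SU}, energy minimizing maps from three dimensions into $\Sp^3$ do not
concentrate. Concentration thus has a cost, and for large $R$ the cost exceeds the saving.

To turn this into a proof we replace a configuration $z=(\psi,a)$ by a
{\it proximal point}, that is a minimizer of the energy plus a squared distance to $z$. The
distance depends on a small length $\sigma$. If $\sigma\ll R^{-3/4}$, proximal points
satisfy $|d_a\psi|\le K/\sigma$. Any two configurations with this bound satisfy
\be
\label{key}
|Q(z)-Q(z')|\le\frac{C}{\sigma}\,\|z-z'\|_\sigma^2\ .
\ee
The right hand side is {\bf quadratic}, so a proximal step which changes the charge by $n$
lowers the energy by at least $c\,\sigma\,n$. If $\sigma\gg R^{-1}$ there is not enough
energy to unwind the knot. The two conditions on $\sigma$ are compatible, and we take
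$\sigma=R^{-5/6}$.

Several ingredients are known. The sublinear growth of the energy is also what drives the
existence theorem of \cite{LY}. Proximal points go back to J.J.Moreau \cite{Mo}, and their
use for gaining regularity is in the spirit of the selection principle of M.Cicalese and
G.P.Leonardi \cite{CL}. The Liouville theorem of the appendix follows the arguments of
\cite{SU}, \cite{HW} and \cite{LW}; see \cite{KS} for stability inequalities in the
Ginzburg-Landau setting. The new point is the combination of these tools with (\ref{key}),
which produces an energy barrier although the energy has no topological lower bound.

\medskip

\noindent{\bf Open Questions} Our method leaves the following two points undecided.

\begin{Ope}
Does $E_\infty$ have a stable knot soliton for every large $Q$ ? What is the smallest
charge for which there is one ?\fin
\end{Ope}

\begin{Ope}
For a fixed large finite $\kappa$, are there stable knot solitons of arbitrarily large
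charge ? Theorem~\ref{th-sol} gives a number of Hopf classes which tends to infinity with
$\kappa$.\fin
\end{Ope}

\noindent{\bf Organisation of the paper.} Section 2 contains the notations and the test
configuration. Section 3 gives the gradient bound for proximal points. In section 4 we
construct a potential well on flat tori, uniformly in the size $L$ of the torus. In section
5 we let $L\to+\infty$ and prove theorem~\ref{th-sol}. Theorems~\ref{th-R} and \ref{th-C}
are proved in section 6. The appendix contains a Liouville theorem for stable solutions.

\section{Preliminaries}

Unless otherwise stated, $C$ and $c$ are positive constants depending only on $W$. We write
$E$ for $E_\kappa$ and $\|\cdot\|_p$ for the $L^p$ norm.

\subsection{The Hopf Fibration and the Hopf Invariant}

We identify $\C^2$ with the quaternions $\Hq$ by $\psi=\psi_1+\psi_2\,{\bf j}$, so that
complex scalars act on the left. Then $\Sp^3=SU(2)$,
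$\Sp^2\subset\Im m(\Hq)=\mathfrak{su}(2)$ and $\hf(\xi)=\xi^{-1}\bi\,\xi$. Let
$\alpha:=\langle\bi\,\xi,d\xi\rangle$ on $\Sp^3$. The spheres are oriented in such a way
that $\hf^\ast\om=2\,d\alpha$ and $\int_{\Sp^3}\alpha\wedge d\alpha=4\pi^2$. When $\psi$
does not vanish we put
\[
\hat\psi:=\psi/|\psi|\ ,\qquad u:=\hf(\psi)\ ,\qquad\eta:=2\,(\hat\psi^\ast\alpha-a)\ .
\]
The differential of $\hf$ doubles the length of the vectors in the kernel of $\alpha$. Hence
\be
\label{id}
|du|^2+|\eta|^2=4\,|d_a\hat\psi|^2\le4\,|\psi|^{-2}\,|d_a\psi|^2\ ,\qquad
u^\ast\om-d\eta=2\,da\ .
\ee
In particular $E_\infty(\psi,a)=\cR_1(u,\eta)$ when $W=0$ and $|\psi|\equiv1$.

\begin{Lm}
\label{lm-hopf}
Let $u:\R^3\to\Sp^2$ be smooth with $du\in L^2\cap L^\infty$. Then $u$ has a limit at
infinity, and for every one form $b\in L^6$ with $2\,db=u^\ast\om$ we have
\be
\label{white}
4\pi^2\,Q(u)=\int_{\R^3}b\wedge db\ .
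\ee
\fin
\end{Lm}
\pf{Lemma~\ref{lm-hopf}} By the Sobolev inequality $u-u_\infty\in L^6$ for some constant
$u_\infty$. Since $u$ is Lipschitz, it tends to $u_\infty$ at infinity. The closed form
$u^\ast\om$ is in $L^{6/5}$, so the integral does not depend on the primitive $b\in L^6$,
and we may take the co-closed one. Cutting off $u-u_\infty$ between the radii $k$ and $2k$
and projecting onto $\Sp^2$, we obtain maps $u_k$ which are constant near infinity, converge
uniformly to $u$, and satisfy $u_k^\ast\om\to u^\ast\om$ in $L^{6/5}\cap L^2$. The co-closed
primitives converge in $L^6$. For $u_k$ the identity (\ref{white}) is Whitehead's formula,
and it passes to the limit.\fin

\subsection{Periodic Configurations}

Let $\T:=\R^3/L\Z^3$ with $L\ge4$. We denote by $X$ the space of pairs $z=(\psi,a)$ of
class $W^{1,2}$ on $\T$, and by $E(z)$ the energy on $\T$. For $0<\sigma\le1$ we put
\[
\|z\|_\sigma^2:=\int_\T\sigma^{-2}|\psi|^2+|a|^2+|d^\ast a|^2\ dx^3\ .
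\]
A gauge transformation $g\in W^{2,2}(\T,\Sp^1)$ acts by
$(\psi,a)\mapsto(g\,\psi,a-\bi\,g^{-1}dg)$. It preserves $E$ and the distances
$\|z-z'\|_\sigma$. Every configuration can be put in {\it Coulomb gauge}, by which we mean
that $d^\ast a=0$ and that the mean value of $a$ has norm at most $2\pi/L$. In this gauge
\be
\label{coul}
\|\nabla a\|_2+\|a\|_6\le C\,(1+\|da\|_2)\ ,
\ee
with $C$ independent of $L$.

Let $\Pi$ be the nearest point projection of $\Hq$ onto its closed unit ball. It is
1-Lipschitz and commutes with rotations. By (\ref{W}), the {\it truncation}
$\psi\mapsto\Pi\psi$ does not increase the energy. Nor does it increase the distance to a
map $\psi_0$ with $|\psi_0|\le1$.

\subsection{Configurations of Large Degree and Small Energy}

The next construction is classical (see \cite{Gr}, \cite{Riv98} and \cite{LY}).

\begin{Lm}
\label{lm-test}
There exists $C_0$ such that for $R\ge1$ and $L\ge4R$ there is a smooth
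$z_\ast=(\psi,a)\in X$ with
\[
|\psi|\equiv1\ ,\qquad|d_a\psi|\le C_0\ ,\qquad E(z_\ast)\le C_0\,R^3\ ,\qquad
\deg\psi\ge R^4\ .
\]
\fin
\end{Lm}
\pf{Lemma~\ref{lm-test}} Let $N:=\lceil R^2\rceil$. Wrapping each of $N$ disjoint discs of
radius $c/R$ once around the sphere gives a smooth map $f:\Sp^2\to\Sp^2$ of degree $N$ with
$|df|\le CR$. Fix a smooth map $\phi:\R^3\to\Sp^3$ of degree one which is constant outside
$\B_{1/2}(0)$. The map $u(x):=f\circ\hf\circ\phi(x/R)$ satisfies $|du|\le C$ and
$Q(u)=N^2$. Let $\xi_0\in\Sp^3$ be a zero of $W$. After a rotation, $u=\hf(\xi_0)$ outside
$\B_{R/2}(0)$.

Let $\psi:\R^3\to\Sp^3$ be a smooth lift of $u$. The exterior of a ball is simply connected,
so we can change the phase of $\psi$ to have $\psi=\xi_0$ outside $\B_R(0)$. Its degree is
$Q(u)$. We take $a:=\psi^\ast\alpha$, that is $\eta=0$. By (\ref{id}), $d_a\psi$ and the
energy density are bounded by $C$ and vanish outside $\B_R(0)$. We then place this ball in
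$\T$.\fin

\section{The Regularity of Proximal Points}

\subsection{A Gradient Bound independent of $\kappa$}

The following lemma is stated for $\mathfrak{su}(2)$-valued connections, as needed in
section 6. The abelian case is $\cA=-a\,\bi$. The expression $\kappa^2(1-|\psi|^2)$ is to
be read as $0$ in (\ref{grad}) and (\ref{prox}) when $\kappa=+\infty$.

\begin{Lm}
\label{lm-grad}
For every $\Lambda>0$ there exists $K_\Lambda$ with the following property. Let
$\kappa\in(0,+\infty]$. Let $\cA$ be an $\mathfrak{su}(2)$-valued one form on $\B_1(0)$ with
$|\cA|\le\Lambda$ and $d^\ast\cA=0$. Let $U(x,\xi)\ge0$ be measurable in $x$ and $C^2$ in
$\xi\in\Hq$, with $\|U(x,\cdot)\|_{C^2(\{|\xi|\le2\})}\le\Lambda$ and
$U(x,\Pi\xi)\le U(x,\xi)$. Assume that $|\psi|\le1$ and that $\psi$ is a finite energy
minimizer, for its boundary data, of
\[
\int_{\B_1(0)}\frac12|d\psi+\cA\psi|^2+\frac{\kappa^2}4(1-|\psi|^2)^2+U(x,\psi)\ dx^3\ .
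\]
Then
\be
\label{grad}
|d\psi+\cA\psi|^2+\kappa^2(1-|\psi|^2)\le K_\Lambda^2\qquad\mbox{in }\B_{1/2}(0)\ .
\ee
\fin
\end{Lm}
\pf{Lemma~\ref{lm-grad}} Assume first $\kappa<+\infty$ and let
$q:=\kappa^2(1-|\psi|^2)\ge0$. The Euler-Lagrange equation is
\be
\label{EL}
-\Delta\psi-\sum_{l=1}^3\left(2\cA_l\,\p_{x_l}\psi+\cA_l^2\,\psi\right)
=q\,\psi-\nabla_\xi U(x,\psi)\ .
\ee
Hence $\psi\in W^{2,p}_{loc}$ for all $p<+\infty$, and
\be
\label{eq-q}
-\frac1{2\kappa^2}\Delta q+|\psi|^2\,q=|d\psi+\cA\psi|^2
+\langle\psi,\nabla_\xi U(x,\psi)\rangle\ .
\ee
For every $v\in C^1_c(\B_1(0),\Hq)$ the second variation gives
\be
\label{second}
\int|dv+\cA v|^2-q\,|v|^2+2\kappa^2\langle\psi,v\rangle^2
+\nabla^2_\xi U(x,\psi)(v,v)\ dx^3\ge0\ .
\ee

It is enough to bound $(3/4-|x|)\,f(x)$ on $\B_{3/4}(0)$, where $f$ is the continuous
function $(|d\psi|^2+q)^{1/2}$. Suppose that the maximum tends to infinity along a sequence
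of data. We translate a maximum point $x_k$ to the origin and dilate by the factor
$f_k(x_k)$. We obtain solutions $\psi_k$ of (\ref{EL})--(\ref{second}) such that
\[
f_k(0)=1\qquad\mbox{and}\qquad f_k\le2\quad\mbox{on balls exhausting }\R^3\ .
\]
The rescaled coefficients $\cA_k$, $\nabla_\xi U_k$ and $\nabla^2_\xi U_k$ tend uniformly to
zero. By (\ref{EL}), $\Delta\psi_k$ is bounded. Along a subsequence $\psi_k\to\psi$ in
$C^1_{loc}(\R^3)$, $q_k\rightharpoonup q$ weakly$^\ast$ in $L^\infty_{loc}$, the rescaled
parameters $\kappa_k$ converge to some $\kappa_\infty\in[0,+\infty]$, and
$-\Delta\psi=q\,\psi$.

Suppose $\kappa_\infty<+\infty$. Then $q=\kappa_\infty^2(1-|\psi|^2)$ and
$|d\psi(0)|^2+q(0)=1$. If $\kappa_\infty=0$ this is impossible, because a bounded harmonic
function is constant. If $\kappa_\infty>0$ then (\ref{second}) passes to the limit, and
lemma~\ref{lm-liou} shows that $\psi$ is a constant unit vector. This is again impossible.

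Suppose $\kappa_\infty=+\infty$. Then $|\psi|\equiv1$ and $q=|d\psi|^2$, so $\psi$ is a
Lipschitz, hence smooth, harmonic map into $\Sp^3$. Let $v\in C^1_c$ be orthogonal to
$\psi$. Inserting $v-|\psi_k|^{-2}\langle\psi_k,v\rangle\psi_k$ in (\ref{second}) and
passing to the limit, we see that $\psi$ is stable. By lemma~\ref{lm-liou} it is constant.
The right hand side of (\ref{eq-q}) therefore tends to zero uniformly on $\B_1(0)$. For any
$t>0$ and $k$ large, $t+4|x|^2$ is a supersolution of (\ref{eq-q}) in $\B_1(0)$ and it is
larger than $q_k$ on the boundary. By the maximum principle $q_k(0)\le t$. Thus
$f_k(0)\to0$, a contradiction.

Assume finally $\kappa=+\infty$. Let $\psi_n$ be a minimizer, with the boundary data of
$\psi$, for the parameter $\kappa=n$ and the potential $U(x,\xi)+|\xi-\psi(x)|^2$. By
truncation we may take $|\psi_n|\le1$, so the $\psi_n$ satisfy a uniform bound
(\ref{grad}). Comparing $\psi_n$ with $\psi$ we see that a subsequence converges weakly in
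$W^{1,2}$ to an $\Sp^3$-valued map $\psi'$, whose energy is at most that of $\psi$ minus
$\|\psi'-\psi\|_2^2$. Hence $\psi'=\psi$, and $\psi$ inherits the bound.\fin

\subsection{The Control of the Magnetic Field}

Let $z_0=(\psi_0,a_0)\in X$ have finite energy and satisfy $|\psi_0|\le1$. A
{\it proximal point} of $z_0$ is a minimizer $z=(\psi,a)$ in $X$ of
\[
E(z)+\frac12\,\|z-z_0\|_\sigma^2
\]
such that $|\psi|\le1$. There is always one. Indeed, after truncation a minimizing sequence
is bounded in $X$, because $\|\nabla a\|_2^2=\|da\|_2^2+\|d^\ast a\|_2^2$, and the
functional is weakly lower semi-continuous. Comparing with $z_0$ gives
\be
\label{diss}
E(z)+\frac12\,\|z-z_0\|_\sigma^2\le E(z_0)\ .
\ee

\begin{Prop}
\label{pr-prox}
There exist $K\ge1$ and $c_0\in(0,1)$, depending only on $W$, such that for all $L\ge4$ and
$\kappa\in(0,+\infty]$ the following holds. If $\sigma\le c_0$ and
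$\sigma^4E(z_0)\le c_0$, then every proximal point $(\psi,a)$ of $z_0$ satisfies
\be
\label{prox}
|d_a\psi|^2+\kappa^2(1-|\psi|^2)\le\frac{K^2}{\sigma^2}\qquad\mbox{on }\T\ .
\ee
\fin
\end{Prop}
\pf{Proposition~\ref{pr-prox}} Let $F:=da$ and $j:=\langle\bi\psi,d_a\psi\rangle$. The
Euler-Lagrange equation for $a$ is $d^\ast F+dd^\ast(a-a_0)+a-a_0=j$. Its exterior
derivative is the London type equation
\be
\label{london}
-\Delta F+F=dj+da_0\ .
\ee
Since $j$ and $da_0$ are in $L^2$, we have $F\in W^{1,2}\subset L^6$.

Let $x\in\T$ and $r\le\sigma$ be such that
\be
\label{smallF}
r^{3/2}\,\|F\|_{L^6(\B_r(x))}\le2\ .
\ee
We dilate $\B_r(x)$ to the unit ball, where the curvature then has $L^6$ norm at most $2$.
In the gauge where $a$ is co-closed and has zero normal component on the boundary, $a$ is
bounded in $W^{1,6}\subset L^\infty$ by a universal constant. We apply the same gauge
transformation to $\psi$ and $\psi_0$. Then $\psi$ satisfies the assumptions of
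lemma~\ref{lm-grad} with the parameter $\kappa\,r$ and
\[
U(y,\xi)=r^2\,W(\xi)+\frac{r^2}{2\sigma^2}\,|\xi-\psi_0(y)|^2\ .
\]
Hence there is $K\ge1$, depending only on $W$, such that (\ref{smallF}) implies
\be
\label{Kr}
|d_a\psi|^2+\kappa^2(1-|\psi|^2)\le K^2\,r^{-2}\qquad\mbox{in }\B_{r/2}(x)\ .
\ee
Taking $r$ small enough we deduce first that $j\in L^\infty$.

We regard (\ref{london}) as an equation for periodic forms on $\R^3$ and solve it by
convolution with $G(x):=e^{-|x|}/(4\pi|x|)$. The gradient of $G$ is integrable, and the
$L^2$ norms of $G$ on the cubes of the unit lattice are summable. Therefore, with $C$
independent of $L$,
\[
\|F\|_\infty\le C\left(\|j\|_\infty+\|da_0\|_2\right)
\le C\left(\|d_a\psi\|_\infty+\sqrt{E(z_0)}\right)<+\infty\ .
\]
Let $\beta:=\max\{\|F\|_\infty,\sigma^{-2}\}$. The radius $r=\beta^{-1/2}\le\sigma$
satisfies (\ref{smallF}) at every point. By (\ref{Kr}),
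\[
\|F\|_\infty\le C\left(K\sqrt\beta+\sqrt{E(z_0)}\right)
\le C\left(K\sigma+\sigma^2\sqrt{E(z_0)}\right)\beta\le\frac\beta2
\]
if $c_0$ is small enough. This forces $\beta=\sigma^{-2}$, and (\ref{Kr}) with $r=\sigma$
is (\ref{prox}).\fin

\section{A Potential Well on Large Tori}

From now on we take
\[
R\ge R_0\ ,\qquad\kappa\in[R,+\infty]\ ,\qquad L\ge4R\ ,\qquad
\sigma:=R^{-5/6}\ ,\qquad M:=C_0\,R^3\ .
\]
We choose $R_0$, depending only on $W$, so large that
\[
\sigma\le c_0\ ,\qquad\sigma^4(M+1)\le c_0\ ,\qquad C_0\le K/\sigma\ ,\qquad
2K\le R\,\sigma\ .
\]
It will be increased twice below. We call $z=(\psi,a)\in X$ {\it tame} if
\[
\frac12\le|\psi|\le1\qquad\mbox{and}\qquad|d_a\psi|\le\frac K\sigma\qquad\mbox{on }\T\ .
\]
The configuration $z_\ast$ of lemma~\ref{lm-test} is tame. By proposition~\ref{pr-prox},
{\bf every proximal point of a configuration of energy at most $M+1$ is tame}.

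If $z$ is tame then $|d\psi|\le K/\sigma+|a|\in L^6$. So $\psi$ is continuous, and we can
define the gauge invariant integer
\[
Q(z):=\deg\hat\psi=\frac1{4\pi^2}\int_\T\hat\psi^\ast\alpha\wedge d(\hat\psi^\ast\alpha)\ .
\]
If tame configurations $z_k$ converge weakly in $X$ to $z$, then $\psi_k$ is bounded in
$W^{1,6}$ and converges uniformly. Hence
\be
\label{closed}
z\mbox{ is tame}\ ,\qquad Q(z_k)=Q(z)\mbox{ for }k\mbox{ large}\ ,\qquad
E(z)\le\liminf_{k\to+\infty}E(z_k)\ .
\ee

\subsection{The Cost of a Change of Degree}

\begin{Lm}
\label{lm-deg}
There exists $C_1\ge1$, depending only on $W$, such that any two tame configurations satisfy
\[
|Q(z)-Q(z')|\le\frac{C_1}{\sigma}\,\|z-z'\|_\sigma^2\ .
\]
\fin
\end{Lm}
\pf{Lemma~\ref{lm-deg}} We use the group structure of $\Sp^3$ and consider
$g:=\hat\psi^{-1}\hat\psi'$. The degree is additive under pointwise products, so
$\deg g=Q(z')-Q(z)$. With a bar for the quaternionic conjugation we have
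\be
\label{dg}
dg=\overline{d_a\hat\psi}\ \hat\psi'+\hat\psi^{-1}\,d_{a'}\hat\psi'
+(a'-a)\ \hat\psi^{-1}\,\bi\,\hat\psi'\ .
\ee
Fix a smooth 3-form $\Omega$ on $\Hq$ which vanishes on $\{|\xi-1|\le1\}$ and has integral
one on $\Sp^3$. Since $|g-1|=|\hat\psi'-\hat\psi|\le2\,|\psi'-\psi|$, the form
$g^\ast\Omega$ vanishes outside
\[
D:=\{|\psi-\psi'|\ge1/2\}\ ,\qquad\mbox{and}\qquad|D|\le4\,\|\psi-\psi'\|_2^2\ .
\]
Each of the first two terms of (\ref{dg}) is bounded by $2K/\sigma$. The third one has rank
at most one, so it occurs at most once in each non zero term of the expansion of
$g^\ast\Omega$. We obtain
\[
|\deg g|\le C\int_D\sigma^{-3}+\sigma^{-2}|a-a'|\ dx^3
\le C\,\sigma^{-3}\,|D|+C\,\sigma^{-1}\|a-a'\|_2^2\ ,
\]
which proves the lemma.\fin

\medskip

We put $\rho^2:=\sigma/(9\,C_1)<1$. The lemma then reads
\be
\label{deg}
\rho^2\,|Q(z)-Q(z')|\le\frac19\,\|z-z'\|_\sigma^2\ .
\ee

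\subsection{The Construction of the Well}

\begin{Prop}
\label{pr-well}
There exists a tame configuration $z_L$ whose energy $E_L:=E(z_L)$ and degree $Q_L:=Q(z_L)$
satisfy
\[
E_L\le M\ ,\qquad Q_L\ge R^4/2\ ,
\]
and which has the following property. Let
\[
\begin{array}{l}
\cZ:=\{z\mbox{ tame}\ ;\ E(z)\le M+1\ ,\ Q(z)=Q_L\}\ ,\\[2mm]
\cU:=\{z=(\psi,a)\in X\ ;\ |\psi|\le1\ ,\ \|z-z_1\|_\sigma\le\rho
\mbox{ for some }z_1\in\cZ\}\ .
\end{array}
\]
Then, the distance being that of $\|\cdot\|_\sigma$,
\be
\label{well}
E(z)\ge E_L+\frac12\,\dist(z,\cZ)^2\qquad\mbox{for all }z\in\cU\ .
\ee
In particular $E(z)\ge E(z_L)$ for every $z\in X$ with $\|z-z_L\|_\sigma\le\rho$. In Coulomb
gauge $z_L$ is smooth, and it is bounded in every $C^l$ norm independently of $L$.\fin
\end{Prop}
\pf{Proposition~\ref{pr-well}} Let $z_L$ minimize
\[
E(z)-\rho^2\,Q(z)\qquad\mbox{among tame configurations with }E(z)\le M\ .
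\]
This class contains $z_\ast$. By (\ref{coul}) a minimizing sequence is bounded in $X$ once
it is put in Coulomb gauge, and by (\ref{closed}) the minimum is achieved. Comparing with
$z_\ast$ we find, for $R_0$ large,
\[
Q_L\ge Q(z_\ast)-\rho^{-2}M\ge R^4-9\,C_0\,C_1\,R^{23/6}\ge R^4/2\ .
\]
Moreover
\be
\label{cone}
E(z')\ge E_L-\rho^2\,|Q(z')-Q_L|\qquad\mbox{for every tame }z'\ .
\ee
This follows from the minimality of $z_L$ if $E(z')\le M$, and from $E_L\le M$ otherwise.

Let $z\in\cU$ and let $z_1\in\cZ$ satisfy $\|z-z_1\|_\sigma\le\rho$. In proving
(\ref{well}) we may assume that $E(z)\le E_L+\rho^2/2\le M+1$. Let $z'$ be a proximal point
of $z$. It is tame. Put $s:=\|z'-z\|_\sigma$. From (\ref{diss}), (\ref{cone}), and
(\ref{deg}) applied to $z'$ and $z_1$, we get
\[
\frac{s^2}2\le E(z)-E(z')\le\frac{\rho^2}2+\rho^2\,|Q(z')-Q(z_1)|
\le\frac{\rho^2}2+\frac{(s+\rho)^2}9\ .
\]
If we had $s\ge2\rho$, the right hand side would be at most $3s^2/8$. Hence $s<2\rho$ and
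$\|z'-z_1\|_\sigma<3\rho$. By (\ref{deg}) the integers $Q(z')$ and $Q_L$ are then equal. So
$z'\in\cZ$, and (\ref{cone}) gives $E(z')\ge E_L$. Now (\ref{diss}) yields
$E(z)\ge E_L+s^2/2$, which implies (\ref{well}). The local minimality of $z_L$ follows by
truncation.

In particular $z_L$ solves the Euler-Lagrange equations of $E$. In Coulomb gauge the
equation for $a$ is $-\Delta a=\langle\bi\psi,d_a\psi\rangle$, and its right hand side is
bounded by $K/\sigma$. Together with (\ref{coul}) this bounds $a$ in $C^{1,1/2}$
independently of $L$. Hence $d\psi$ is bounded as well. The equation for $\psi$ expresses
$\Delta\psi$ as a smooth function of $(\psi,d\psi,a)$, also when $\kappa=+\infty$. Interior
elliptic estimates then give the $C^l$ bounds, with constants depending on $l$, $R$,
$\kappa$ and $W$.\fin

\subsection{Oscillation at Unit Scale}

The next lemma will be used in section 6.

\begin{Lm}
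\label{lm-osc}
There exists $\gamma>0$, depending on $R$ and $W$ but not on $L$, such that for every
$(\psi,a)\in\cZ$ the map $u=\hf(\psi)$ satisfies
\be
\label{osc}
\inf_{\xi\in\Im m(\Hq)}\|u-\xi\|_{L^2(\B_1(x))}\ge\gamma\qquad\mbox{for some }x\in\T\ .
\ee
\fin
\end{Lm}
\pf{Lemma~\ref{lm-osc}} By (\ref{id}) we have $|du|\le4K/\sigma$ and
$\|du\|_2^2\le32\,(M+1)$. Let $t>0$ be small. If (\ref{osc}) fails for a sufficiently small
$\gamma=\gamma(t,K/\sigma)$, the Lipschitz bound shows that the oscillation of $u$ is at
most $t$ on every unit ball. We mollify $u$ at the scale $1$ and project onto $\Sp^2$. The
resulting map $u'$ is homotopic to $u$, and it satisfies $|du'|\le C\,t$ and
$\|du'\|_2^2\le C\,(M+1)$.

Lifting the homotopy we get $u'=\hf(\psi')$ for an $\Sp^3$-valued map $\psi'$ of degree
$Q_L$. So $(u')^\ast\om/2$ is exact, and $4\pi^2Q_L=\int_\T b\wedge db$ for any of its
primitives $b$. The co-exact primitive satisfies $\|b\|_3\le C\,\|db\|_{3/2}$, where $C$ is
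independent of $L$ by scaling. Hence
\[
1\le Q_L\le C\,\|du'\|_3^4\le C\,\big(t\,(M+1)\big)^{4/3}\ ,
\]
which is false for $t$ small.\fin

\section{The Asymptotic when $R$ and $\kappa$ are fixed and $L\to+\infty$}

\subsection{A Vakulenko-Kapitanskii type Inequality}

\begin{Lm}
\label{lm-VK}
Let $(\psi,a)$ be smooth on $\R^3$, with energy $0<E<+\infty$. Assume that
$1/2\le|\psi|\le1$, $|d_a\psi|\le K/\sigma$, $a\in L^6$ and $d^\ast a=0$. Then
$u=\hf(\psi)$ satisfies
\[
|Q(u)|\le C\,\big(E^{4/3}+\sigma^{-1}E\big)\ .
\]
\fin
\end{Lm}
\pf{Lemma~\ref{lm-VK}} By (\ref{id}) and the assumptions on $a$,
\[
\|u^\ast\om\|_1+\|\eta\|_2^2+\|\nabla a\|_2^2+\|a\|_6^2\le C\,E\ ,\qquad
\|\eta\|_\infty\le C/\sigma\ .
\]
Let $a_\ell$ be a mollification of $a$ at the scale $\ell$. Then
$\|a_\ell\|_\infty\le C\sqrt{E/\ell}$ and $\|a-a_\ell\|_2\le C\,\ell\sqrt E$. We apply
lemma~\ref{lm-hopf} with $b=a+\eta/2$, use $u^\ast\om=2\,da+d\eta$, and integrate by parts :
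\[
8\pi^2Q(u)=\int\left(a_\ell+\frac\eta2\right)\wedge u^\ast\om
+2\int(a-a_\ell)\wedge da+\int d(a-a_\ell)\wedge\eta\ .
\]
The right hand side is bounded by $C\,(\ell^{-1/2}E^{3/2}+\sigma^{-1}E+\ell\,E+E)$. We
choose $\ell=E^{1/3}$.\fin

\subsection{The Extraction of a Soliton}

\pf{Theorem~\ref{th-sol}} Let $L_k\to+\infty$. Let $z_k=(\psi_k,a_k)$ be the configurations
of proposition~\ref{pr-well} on the corresponding tori $\T_k$, in Coulomb gauge. They are
bounded in every $C^l$ norm. By (\ref{id}) and (\ref{coul}) the forms
$b_k:=\hat\psi_k^\ast\alpha=a_k+\eta_k/2$ are bounded in $L^6(\T_k)$, and
\be
\label{db}
\|db_k\|_1\le\frac14\,\|du_k\|_2^2\le8M\ .
\ee
In particular $Q(z_k)$ is bounded. We may assume that it is a constant
$\overline Q\ge R^4/2$.

\step{The degree is carried by finitely many profiles} The forms $b_k$ are uniformly
Lipschitz and bounded in $L^6$, so the set $\{|b_k|\ge1/M\}$ is covered by a bounded number
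of unit balls. We pass to a subsequence and group the balls which stay at bounded distance
from each other. This gives $r_0>0$ and points $x_k^1,\dots,x_k^n$, whose mutual distances
tend to infinity, such that $|b_k|<1/M$ outside the balls $\B_{r_0}(x_k^i)$. By (\ref{db}),
for $r\ge r_0$ and $k$ large,
\[
\left|4\pi^2\,\overline Q-\sum_{i=1}^n\int_{\B_r(x^i_k)}b_k\wedge db_k\right|\le8\ .
\]
Along a further subsequence, $z_k(x_k^i+\cdot)$ converges in $C^\infty_{loc}(\R^3)$ to a
critical point $z^i=(\psi^i,a^i)$ of energy $E^i$. It satisfies $1/2\le|\psi^i|\le1$,
$|d_{a^i}\psi^i|\le K/\sigma$, $a^i\in L^6$ and $d^\ast a^i=0$, and $\sum_iE^i\le M$. By
lemma~\ref{lm-hopf} the map $\hf(\psi^i)$ has a limit at infinity, and its Hopf invariant
$Q^i$ is given by (\ref{white}). We let $k\to+\infty$ and then $r\to+\infty$. Since
$8<4\pi^2$ and the degrees are integers, we obtain $\sum_iQ^i=\overline Q$.

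\step{The choice of a profile} Among the indices with $Q^i>0$ there is one for which
\[
E^i\le\frac M{\overline Q}\ Q^i\le\frac{2\,C_0}{R}\,Q^i\ .
\]
We fix this index. Lemma~\ref{lm-VK} gives $Q^i\le C\,(E^i)^{4/3}+C\,R^{-1/6}\,Q^i$. For
$R_0$ large the last term can be absorbed, and therefore
\[
c\,R\,E^i\le Q^i\le C\,(E^i)^{4/3}\ ,\qquad0<E^i\le C_0\,R^3\ .
\]
It follows that $E^i\ge c\,R^3$, and then that $c\,R^4\le Q^i\le C\,R^4$. This proves i) for
$z=(\psi,a):=z^i$.

\step{Local minimality} We translate so that $x_k^i=0$, and we take $\delta:=\sigma\rho/2$.
Let $\tilde z=(\tilde\psi,\tilde a)$ be a perturbation of $z$ as in ii), so that
$\|\tilde z-z\|_\sigma<\rho$. By truncation we may assume $|\tilde\psi|\le1$. Using the
quaternionic product we define
\[
\tilde z_k:=\big(\psi_k\,\psi^{-1}\,\tilde\psi\ ,\ a_k+\tilde a-a\big)\ .
\]
It coincides with $z_k$ outside a fixed compact set, so for $k$ large it is a configuration
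on $\T_k$. If $\kappa=+\infty$ and $|\tilde\psi|\equiv1$, it satisfies the constraint. Since
$z_k\to z$ in $C^\infty_{loc}$, we have
\[
\|\tilde z_k-z_k\|_\sigma\to\|\tilde z-z\|_\sigma\qquad\mbox{and}\qquad
E(\tilde z_k)-E(z_k)\to E(\tilde z)-E(z)\ .
\]
By proposition~\ref{pr-well} the last limit is non negative. This proves ii).\fin

\section{The Asymptotics $\tau\to0$ and $\ep\to0$ for Critical Points}

In this section $W=0$, $\kappa=+\infty$ and $R=R_0$. The constants $M$, $\sigma$, $\rho$ and
$\gamma$ are thus universal.

\subsection{Critical Points of $\cR_\tau$}

\pf{Theorem~\ref{th-R}} Let $(u,\eta)$ be the smooth pair associated to $z_L=(\psi,a)$.
Given a smooth variation $(u_t,\eta_t)$ on $\T$, we lift $u_t$ to a smooth variation $\psi_t$
of $\psi$ and put $a_t:=\psi_t^\ast\alpha-\eta_t/2$. By (\ref{id}) and
proposition~\ref{pr-well}, $\cR_1(u_t,\eta_t)\ge\cR_1(u,\eta)$ for $t$ small. So $(u,\eta)$
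is a stable critical point of $\cR_1$ on $\T$. After a translation, lemma~\ref{lm-osc} and
the Poincar\'e inequality give
\be
\label{cell}
\osc_{\B_1(0)}u\ge c\qquad\mbox{and}\qquad c\le E_L\le M\ .
\ee
We regard $(u,\eta)$ as a periodic pair on $\R^3$ and pull it back by
$x\mapsto x/\sqrt\tau$. The result is a smooth critical point of $\cR_\tau$, of period
$L\sqrt\tau$, whose energy in each cell is $\sqrt\tau\,E_L$.

For i) we take $L=4/\sqrt\tau$. The unit ball is then contained in one cell, which gives
both the stability and the energy bound.

For ii) we take $L=(t\,\tau)^{-1/3}$ with $t:=\delta/(2M)$. The period $t^{-1/3}\tau^{1/6}$
tends to zero, and the mean value of the energy density is $t\,E_L\in[c\,t,\delta/2]$. Along
a sequence $\tau_k\to0$ this mean value converges to some $\theta\in(0,\delta)$, and the
densities converge to $\theta\,dx^3$. Any fixed ball contains a full cell for $k$ large, so
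the bound on the oscillation follows from (\ref{cell}).\fin

\subsection{Critical Points of $CYMH^{\la,\mu}_\ep$}

Let $\tau:=\mu\,\ep$ and $m^2:=\mu/\ep$. The $CYMH^{\la,\mu}_\ep$ energy of the pull back of
$(u,A)$ by $x\mapsto x/\sqrt\tau$ is $\sqrt\tau$ times
\[
\cC_m(u,A):=\frac12\int|A|^2+|F_A|^2+m^2\,|d_Au|^2+\frac{\la\,m^4}2(1-|u|^2)^2\ dx^3\ .
\]
We shall show that the well of section 4 persists for large $m$. In this subsection $o(1)$
denotes a quantity which tends to zero as $m\to+\infty$, for fixed $\la$,
{\bf uniformly in $L$}.

\begin{Prop}
\label{pr-C}
There exists $m_0$, depending only on $\la$, such that for $m\ge m_0$ and $L\ge4R_0$ the
Lagrangian $\cC_m$ has a smooth stable critical point $(u,A)$ on $\T$ with
\[
\cC_m(u,A)\le M\ ,\qquad1-o(1)\le|u|\le1\ ,\qquad\|u-\hf(\psi_1)\|_2=o(1)
\]
for some $(\psi_1,a_1)\in\cZ$.\fin
\end{Prop}

We first establish an elliptic estimate.

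\begin{Lm}
\label{lm-BW}
For every $\Lambda$ there exists $C_\Lambda$, independent of $L$, with the following
property. Let $\cA\in W^{1,2}$ be an $\mathfrak{su}(2)$ connection on $\T$ and let
$\Psi\in W^{2,2}(\T,\mathfrak{su}(2))$. Assume that $|\Psi|\le1$ and that
$\|F_\cA\|_2+\|d_\cA\Psi\|_2+\|d_\cA^\ast d_\cA\Psi\|_2\le\Lambda$. Then
\[
\|\nabla_\cA d_\cA\Psi\|_2+\|d_\cA\Psi\|_6\le C_\Lambda\qquad\mbox{and}\qquad
\|1-|\Psi|\|_\infty\le C_\Lambda\,\|1-|\Psi|\|_2^{1/4}\ .
\]
\fin
\end{Lm}
\pf{Lemma~\ref{lm-BW}} The form $\beta:=d_\cA\Psi$ satisfies $d_\cA\beta=[F_\cA,\Psi]$. The
Bochner-Weitzenb\"ock formula gives
\[
\|\nabla_\cA\beta\|_2^2\le\|d_\cA\beta\|_2^2+\|d^\ast_\cA\beta\|_2^2
+C\int_\T|F_\cA|\,|\beta|^2\ dx^3\le C_\Lambda\left(1+\|\beta\|_6^{3/2}\right)\ ,
\]
where we used $\|\beta\|_4^2\le\|\beta\|_2^{1/2}\|\beta\|_6^{3/2}$. By the Kato and Sobolev
inequalities $\|\beta\|_6\le C\,(\|\beta\|_2+\|\nabla_\cA\beta\|_2)$, and the first estimate
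follows. Hence $d|\Psi|$ is bounded in $L^6$ and $|\Psi|$ is bounded in $C^{0,1/2}$. If
$1-|\Psi|$ equals $s$ at some point, it is thus at least $s/2$ on a ball of radius
$s^2/C_\Lambda$. This gives the second estimate.\fin

\medskip

\pf{Proposition~\ref{pr-C}} We restore the gauge invariance by introducing an extra field.
Let $Y$ be the space of triples $y=(\psi,\cA,\Phi)$ of class $W^{1,2}$ on $\T$, where $\psi$
takes values in $\Sp^3$, and where the one form $\cA$ and the function $\Phi$ take values in
$\mathfrak{su}(2)$. We put
\[
\cC(y):=\frac12\int_\T|d\psi+\cA\psi|^2+|F_\cA|^2+m^2\,|d_\cA\Phi|^2
+\frac{\la\,m^4}2(1-|\Phi|^2)^2\ dx^3\ .
\]
This energy is invariant under the action
$y\mapsto(g^{-1}\psi,\ g^{-1}dg+g^{-1}\cA g,\ g^{-1}\Phi g)$ of $g\in W^{2,2}(\T,\Sp^3)$.
Moreover $\cC(1,A,u)=\cC_m(u,A)$.

\step{Smoothing the Higgs field} The operator $1+d_\cA^\ast d_\cA$ from $W^{2,2}$ to $L^2$ is
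an injective compact perturbation of $1-\Delta$, and it depends continuously on
$\cA\in W^{1,2}$. Hence
\[
\Psi:=(1+d_\cA^\ast d_\cA)^{-1}\Phi\ \in W^{2,2}
\]
depends continuously on $(\cA,\Phi)\in W^{1,2}\times L^2$. It is the minimizer of
$\|d_\cA\Psi\|_2^2+\|\Psi-\Phi\|_2^2$. Assume that $|\Phi|\le1$ and $\cC(y)\le M$. Then
$|\Psi|\le1$ by truncation, and
\[
\|d_\cA\Psi\|_2^2+\|\Psi-\Phi\|_2^2\le\|d_\cA\Phi\|_2^2\le\frac{2M}{m^2}\ ,\qquad
\|1-|\Phi|^2\|_2^2\le\frac{4M}{\la\,m^4}\ .
\]
Since $d_\cA^\ast d_\cA\Psi=\Phi-\Psi$, lemma~\ref{lm-BW} applies. Interpolating between
$L^2$ and $L^6$ we obtain
\be
\label{small}
\|\Psi-\Phi\|_2+\|1-|\Psi|\|_2+\|1-|\Psi|\|_\infty+\|d_\cA\Psi\|_2+\|d_\cA\Psi\|_4=o(1)\ .
\ee

\step{The admissible class} We decompose $\cA=-a\,\bi+\cA^T$, where $a$ is real and $\cA^T$
is orthogonal to $\bi$. Let
\[
\cN:=\{y\in Y\ ;\ |\Phi|\le1\ ,\ \cC(y)\le E_L\ ,\ \Psi=|\Psi|\,\bi\ ,\ (\psi,a)\in\cU\}\ .
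\]
This class contains $(\psi,-a\,\bi,\bi)$ for $(\psi,a)=z_L$. For $y\in\cN$ we have
\be
\label{trans}
d_\cA\Psi=d|\Psi|\,\bi+|\Psi|\,[\cA^T,\bi]\ .
\ee
Thus $|\cA^T|\le|d_\cA\Psi|$ for $m$ large, and $\|\cA^T\|_2+\|\cA^T\|_4=o(1)$ by
(\ref{small}). Since
\[
d\psi+\cA\psi=d_a\psi+\cA^T\psi\qquad\mbox{and}\qquad
\langle F_\cA,\bi\rangle=-da+\langle\cA^T\wedge\cA^T,\bi\rangle\ ,
\]
we deduce $E_\infty(\psi,a)\le E_L+o(1)$. Then (\ref{well}) gives, for $m_0$ large,
\be
\label{inside}
\dist\big((\psi,a),\cZ\big)=o(1)<\rho/2\qquad\mbox{for every }y\in\cN\ .
\ee

\step{Existence of a minimizer in $\cN$} Here $m$ and $L$ are fixed. The class $\cN$ is
invariant under $\Sp^1$-valued gauge transformations. We can therefore take a minimizing
sequence $y_k$ for which $a_k$ is in Coulomb gauge, and hence bounded in $W^{1,2}$. By
lemma~\ref{lm-BW} and (\ref{trans}), $\cA_k$ is bounded in $L^6$. By the same lemma
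$d_{\cA_k}\Psi_k$ is then bounded in $W^{1,2}$, and by (\ref{trans}) so is $\cA_k^T$. It
follows that $y_k$ is bounded in $W^{1,2}$. Let $y$ be the weak limit of a subsequence.

The energy $\cC$ is weakly lower semi-continuous, and the equation defining $\Psi_k$ passes
to the limit. Let $z_k\in\cZ$ be at distance at most $\rho$ from $(\psi_k,a_k)$. Since their
energy is bounded, the $z_k$ are bounded in $X$, and by (\ref{closed}) their weak limits
belong to $\cZ$. Hence $(\psi,a)\in\cU$. So $y$ belongs to $\cN$ and minimizes $\cC$ there.

\step{The constraints are not active} We claim that $y$ is a local minimizer of $\cC$ in $Y$
for the topology of $L^2\times W^{1,2}\times L^2$. Otherwise there are $\tilde y$
arbitrarily close to $y$ with $\cC(\tilde y)<\cC(y)$. By truncation we may assume
$|\tilde\Phi|\le1$. The map $\tilde\Psi/|\tilde\Psi|$ is close to $\bi$ in $W^{2,2}$. Using
a local section of $\hf$ we find $g$, close to $1$ in $W^{2,2}$, such that
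$g^{-1}\tilde\Psi g=|\tilde\Psi|\,\bi$. After this gauge transformation
$(\tilde\psi,\tilde a)$ is still at distance less than $\rho/2$ from $(\psi,a)$. By
(\ref{inside}) it belongs to $\cU$. Then $\tilde y\in\cN$, which contradicts the minimality
of $y$.

\step{Regularity} The triple $y$ therefore solves
\[
d_\cA^\ast F_\cA=-(d\psi+\cA\psi)\,\psi^{-1}-m^2\,[\Phi,d_\cA\Phi]\ ,\qquad
d_\cA^\ast d_\cA\Phi=\la\,m^2\,(1-|\Phi|^2)\,\Phi\ .
\]
By Uhlenbeck's theorem \cite{Uh}, on every small enough ball there is a $W^{2,2}$ gauge
transformation after which $d^\ast\cA=0$. In this gauge the first equation is a subcritical
elliptic system with a right hand side in $L^2$, so
$\cA\in W^{2,2}_{loc}\subset L^\infty_{loc}$. Any modification of $\psi$ in a small ball is
small in $L^2$. Hence $\psi$ minimizes $\int|d\psi+\cA\psi|^2$ in small balls, and by
lemma~\ref{lm-grad} it is locally Lipschitz. A standard bootstrap in the three
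Euler-Lagrange equations now shows that $y$ is smooth in this gauge.

The gauge invariant fields $u:=\psi^{-1}\Phi\,\psi$ and $A:=\psi^{-1}(d\psi+\cA\psi)$ are
thus smooth on $\T$, and $g=\psi\in W^{2,2}$ transforms $y$ into $(1,A,u)$. So $(u,A)$ is a
stable critical point of $\cC_m$ with $\cC_m(u,A)\le E_L\le M$.

The equation for $\Phi$ gives $\|d_\cA^\ast d_\cA\Phi\|_2\le2\sqrt{\la M}$. Applying
lemma~\ref{lm-BW} to $\Phi$ we get $\|1-|u|\|_\infty=o(1)$. Finally
$\|u-\hf(\psi)\|_2=\|\Phi-\bi\|_2=o(1)$ by (\ref{small}), and by (\ref{inside}) there is
$(\psi_1,a_1)\in\cZ$ with $\|\hf(\psi)-\hf(\psi_1)\|_2=o(1)$.\fin

\medskip

\pf{Theorem~\ref{th-C}} Let $(u,A)$ be given by proposition~\ref{pr-C}. For $m$ large, $u$
satisfies (\ref{osc}) with $\gamma/2$ in place of $\gamma$. Since $|du|\le|d_Au|+2|A|$, we
obtain after a translation
\[
\osc_{\B_1(0)}u\ge c\qquad\mbox{and}\qquad c\le\cC_m(u,A)\le M\ .
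\]
This is the analogue of (\ref{cell}). We have $m\to+\infty$ as $\ep\to0$, and all the
estimates are uniform in $L$. We can therefore make the same two choices of $L$ as in the
proof of theorem~\ref{th-R}, and conclude in the same way.\fin

\appendix
\section{Appendix}
\subsection{A Liouville Theorem for Stable Solutions with Values in $\R^4$}

\begin{Lm}
\label{lm-liou}
Let $\kappa\in(0,+\infty]$ and let $\psi:\R^3\to\R^4$, with $|\psi|\le1$, be a smooth stable
critical point of $\int\frac12|d\psi|^2+\frac{\kappa^2}4(1-|\psi|^2)^2\,dx^3$. For
$\kappa=+\infty$ this means a smooth stable harmonic map into $\Sp^3$. Then $\psi$ is a
constant unit vector.\fin
\end{Lm}
\pf{Lemma~\ref{lm-liou}} Let $w:=1-|\psi|^2$. Let $q:=\kappa^2w$ if $\kappa<+\infty$ and
$q:=|d\psi|^2$ otherwise, and put $e:=|d\psi|^2+q\,w/2$. Then
\be
\label{A1}
-\Delta\psi=q\,\psi\ ,\qquad\frac12\Delta w=q\,|\psi|^2-|d\psi|^2\ .
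\ee

\step{The stability inequality} Let $(\xi_s)_{s=1,\dots,4}$ be the canonical basis of $\R^4$,
$\psi^s:=\langle\psi,\xi_s\rangle$ and $v_s:=\xi_s-\psi^s\,\psi$. For $\kappa<+\infty$ the
Jacobi operator is $Jv=-\Delta v-q\,v+2\kappa^2\langle\psi,v\rangle\psi$. From (\ref{A1}) we
get $Jv_s=2\,\nabla\psi^s\cdot\nabla\psi-q\,v_s$. For $\kappa=+\infty$ the fields $v_s$ are
tangent to $\Sp^3$, $Jv$ is the tangential part of $-\Delta v-q\,v$, and the same formula
holds. We have $\sum_s|v_s|^2=3+w^2$, and therefore
\[
\sum_s\langle v_s,Jv_s\rangle\le2\,|d\psi|^2-3\,q=-|d\psi|^2-3\,q\,w-\frac32\Delta w\ .
\]
For $\chi\in C_c^\infty(\R^3)$ the second variation along $\chi\,v_s$ is
$\int|d\chi|^2|v_s|^2+\chi^2\langle v_s,Jv_s\rangle$. Summing over $s$ gives
\be
\label{A2}
\int\chi^2\,e\ dx^3\le\int(3+w^2)\,|d\chi|^2-\frac32\,w\,\Delta(\chi^2)\ dx^3\ .
\ee
In particular $\int_{\B_r(0)}e\ dx^3\le C\,r$ for all $r>0$.

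\step{Small energy regularity} In the absence of a gauge field the usual monotonicity
formula holds :
\be
\label{A3}
\frac d{dr}\left(\frac1r\int_{\B_r(x)}e\ dx^3\right)\ge
\frac2r\int_{\p\B_r(x)}|\p_r\psi|^2\ dvol\ .
\ee
From (\ref{A1}) we get $\Delta e\ge2\,q^2|\psi|^2-4\,q\,|d\psi|^2$. The right hand side is
at least $-4\,e^2$ where $|\psi|^2\ge1/2$, and elsewhere $q\le4\,e$. So
$\Delta e\ge-16\,e^2$. By Schoen's argument (\cite{Sc}, see \cite{CS} for the
Ginzburg-Landau case), these two facts give universal constants $\delta_0$ and $C$ such that
\be
\label{A4}
\int_{\B_r(x)}e\ dx^3<\delta_0\,r\qquad\Longrightarrow\qquad
e\le C\,r^{-2}\quad\mbox{in }\B_{r/4}(x)\ .
\ee

\step{The blow down} The map $\psi_t(x):=\psi(t\,x)$ is a stable solution for the parameter
$\kappa\,t$. Denote by $w_t$, $q_t$ and $e_t$ the associated quantities. Along a sequence
$t\to+\infty$ we have $\psi_t\rightharpoonup v$ in $W^{1,2}_{loc}$, $w_t\to0$ in $L^2_{loc}$,
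and $e_t\,dx^3\rightharpoonup\nu$ as Radon measures. The map $v$ takes values in $\Sp^3$.
The conservation laws $d^\ast(\psi^s\,d\psi^{s'}-\psi^{s'}d\psi^s)=0$ pass to the limit, so
$v$ is weakly harmonic. By (\ref{A3}) it is homogeneous of degree zero. By (\ref{A2}),
\be
\label{A5}
\int\chi^2\,d\nu\le3\int|d\chi|^2\ dx^3\qquad\mbox{for all }\chi\in C^\infty_c(\R^3)\ .
\ee
The closed set $\Sigma$ of points $x$ such that $\nu(\overline{\B}_r(x))\ge\delta_0\,r$ for
all $r>0$ has locally finite ${\mathcal H}^1$ measure. Such a set has zero capacity
(\cite{EG}, Section 4.7), so (\ref{A5}) gives $\nu(\Sigma)=0$.

Outside $\Sigma$ the densities $e_t$ are locally bounded, by (\ref{A4}). So is $q_t$. This
is clear for $\kappa=+\infty$. For $\kappa<+\infty$, on a ball $\B_r(x_0)$ where $e_t$ is
bounded we have $|\psi_t|^2\ge1/2$ for $t$ large and
\[
-\frac{\Delta q_t}{2\,\kappa^2t^2}+|\psi_t|^2\,q_t=|d\psi_t|^2\ ,\qquad
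q_t\le\kappa^2t^2\ .
\]
We can then compare $q_t$ with $C'+\kappa^2t^2\,|x-x_0|^2/r^2$, where $C'$ is independent of
$t$, and we find $q_t(x_0)\le C'$. Hence, outside $\Sigma$, $\psi_t\to v$ in $C^1_{loc}$ and
$q_t\,w_t\to0$ locally uniformly. We conclude that $\nu=|dv|^2\,dx^3$.

Write $v(x)=v_0(x/|x|)$. The map $v_0:\Sp^2\to\Sp^3$ is weakly harmonic, and hence smooth
\cite{Hel}. We take radial functions $\chi$ in (\ref{A5}). The infimum of
$\int_0^{\infty}r^2\,(\chi')^2\,dr\,/\int_0^{\infty}\chi^2\,dr$ is $1/4$, so
\[
\int_{\Sp^2}|dv_0|^2\ dvol\le3\pi\ .
\]
A non constant harmonic map from $\Sp^2$ into $\Sp^3$ is a branched conformal covering of a
great sphere \cite{Cal}, and for such a map this integral is at least $8\pi$. Thus $v$ is
constant and $\nu=0$. It follows that $t^{-1}\int_{\B_t(0)}e\ dx^3\to0$ along our sequence.
By (\ref{A3}), $e$ vanishes identically.\fin

\end{document}
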